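# Analyticity and cluster repulsion in supercritical percolation on every transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for Bernoulli bond percolation on every infinite transitive graph, the percolation probability, the free energy and all moments of the finite cluster size are analytic throughout the supercritical phase. We also prove Pete's exponential cluster repulsion conjecture. Both results follow from one estimate: when $p$ varies in a short supercritical interval, the number of edges that can affect whether a vertex is connected to infinity has an exponential tail.

## 1. Introduction

Throughout, $G=(V,E)$ is an infinite connected graph with degrees at most $d$. We write $\mathbb P_p$ for Bernoulli bond percolation and $C_o$ for the cluster of a vertex $o$. Put
$$\theta(p)=\mathbb P_p(|C_o|=\infty),\qquad \chi_j(p)=\mathbb E_p\big[|C_o|^j;\ |C_o|<\infty\big],\qquad \kappa(p)=\mathbb E_p\big[1/|C_o|\big].$$

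Tang [Ta] showed that a first moment over cutsets locates $p_c$ on every graph, and that $\theta$ is analytic on $(p_c,1)$ for a class of periodic trees. The latter is an instance of a basic question: is $p_c$ the only singularity of these functions? On transitive graphs they are analytic below $p_c$, by subcritical sharpness and an argument of Kesten [Ke]. We settle the supercritical side.

**Theorem 1 (analyticity).** *Let $G$ be transitive with $p_c<1$. Then $\theta$ and $\chi_j$, $j=1,2,\dots$, are analytic on $(p_c,1]$, and $\kappa$ is analytic on $(p_c,1)$.*

When $C_o$ is finite, let $T_o$ be the number of edges joining $C_o$ to an infinite cluster. The next theorem proves a conjecture of Pete [Pe2, Conjecture 12.32].

**Theorem 2 (cluster repulsion).** *Let $G$ be transitive and $p\in(p_c,1)$. There is $c>0$ such that*
$$\mathbb P_p(|C_o|<\infty,\ T_o\ge t)\le e^{-ct}\qquad\text{for all }t\ge1.$$

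### Previous results

- On $\mathbb Z^d$, Pete [Pe1] proved cluster repulsion. Georgakopoulos and Panagiotis [GP] proved analyticity of $\theta$, answering a question of Kesten from 1981.
- On nonamenable transitive graphs, Hermon and Hutchcroft [HH] proved that the size of a finite supercritical cluster has an exponential tail. This gives both repulsion and analyticity. They also showed that no amenable transitive graph has such a tail.
- On transitive graphs of polynomial growth, Martineau and Panagiotis [MP] proved repulsion and analyticity of $\theta$, building on [CMT].
- On all transitive graphs, Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST] proved supercritical sharpness. Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven [DLRSV] proved anchored isoperimetry, and recorded Pete's conjecture as open in October 2026.

To our knowledge, both problems were open for amenable graphs of superpolynomial growth, a class that includes lamplighter groups and groups of intermediate growth. On these graphs cluster sizes have no exponential tail, block renormalisation is unavailable, and minimal cutsets need not be coarsely connected.

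### The main estimate

Given a configuration, write $x\approx y$ if $x$ and $y$ lie in the same cluster or both lie in infinite clusters. Write $x\approx\infty$ if the cluster of $x$ is infinite. This defines an equivalence relation on $V\cup\{\infty\}$.

For an interval $I=[p_-,p_+]$, let $\omega_-\subset\omega_+$ be the standard coupling of $\mathbb P_{p_-}$ and $\mathbb P_{p_+}$. Let $N_I(x,y)$ be the least size of an edge set $N$ such that, for $\omega_-\subset\omega\subset\omega_+$, whether $x\approx y$ in $\omega$ depends only on $\omega\cap N$.

If $N_I(x,y)$ is finite, the smallest such $N$ consists of the edges of $\omega_+\setminus\omega_-$ that are pivotal for some such $\omega$ with $\omega\setminus\omega_-$ finite. This set is measurable.

Call $p_0$ **stable** if there are $c>0$ and an interval $I$, which is a neighbourhood of $p_0$ in $[0,1]$, such that
$$\sup_{x\in V,\ y\in V\cup\{\infty\}}\mathbb E\, e^{cN_I(x,y)}<\infty .$$

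**Theorem 3.**

*(a) If $G$ is transitive, every $p_0\in(p_c,1]$ is stable.*

*(b) Let $G$ be any graph of bounded degree. Suppose that there are $q_0\in(0,1)$, $c_0>0$ and $\alpha\in(2/3,1)$ with*
$$\mathbb P_{q_0}(S\nleftrightarrow\infty)\le e^{-c_0|S|^\alpha}\quad\text{for all finite }S\subset V.\tag{H}$$
*Then every $p_0\in(q_0,1]$ is stable.*

Part (b) is the heart of the paper. It is a first moment argument over systems of cutsets, in three steps.

1. At a slightly smaller parameter, we partition $V$ into Voronoi cells of the large clusters. In *every* configuration, there are very few cutsets that respect these cells.
2. The cutsets depend on the configuration, so they might run through atypical regions far from large clusters. To exclude this, we plant extra atypical regions and apply the deterministic count to the modified configuration. This is the main new step.
3. In typical regions, sprinkling is likely to open a path across a long cutset. This outweighs the small entropy left in step 1.

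## 2. Inputs

For $S\subset V$, let $\partial S$, $E(S)$ and $\bar E(S)$ be the sets of edges with exactly one, both, and at least one endpoint in $S$. Balls are denoted $B(v,r)$. For finite $S$, put
$$\Phi(S)=\min\{|\partial S'|:S\subset S',\ S'\text{ finite}\}.$$

A set $S$ is **solid** if it is finite, nonempty and connected, and all components of $V\setminus S$ are infinite. The **hull** $\hat D$ of a finite connected set $D$ is the union of $D$ and the finite components of $V\setminus D$. It is solid, and $\partial\hat D\subset\partial D$.

We use the following known results about a transitive graph with $p_c<1$.

**(I1) Sharpness** [DERST, Theorem 2, with $n=\Phi(S)$]. For $q_0\in(p_c,1)$ there is $c>0$ such that $\mathbb P_{q_0}(S\nleftrightarrow\infty)\le e^{-c\Phi(S)}$ for all finite $S$.

**(I2) Isoperimetry** (Coulhon and Saloff-Coste; see [LP, Lemma 10.46]). Every finite nonempty $S$ satisfies $|\partial S|\ge |S|/(2r)$, where $r$ is the least radius with $|B(o,r)|\ge2|S|$.

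**(I3) Growth** (Gromov and Trofimov; see [Wo, Theorem 5.11]). One of the following holds.

- $|B(o,r)|/r^j\to\infty$ for every $j$.
- $G$ is quasi-isometric to a Cayley graph of a nilpotent group, and $|B(o,r)|\asymp r^{\nu}$ for an integer $\nu\ge2$.

In the second case, by [BB, Ti], there is $\ell$ such that for every solid $S$ the outer endpoints of $\partial S$ form an *$\ell$-connected* set. This means that any two of them are joined by a chain in this set with steps of length at most $\ell$.

**(I4) Local uniqueness** [CMT, Proposition 1.3]. Suppose $G$ has polynomial growth and $p>p_c$. For large $m$, the following both hold with probability at least $1-e^{-\sqrt m}$:

- $B(v,m/10)$ is connected to the boundary of $B(v,m)$;
- at most one cluster of the configuration restricted to $B(v,m/2)$ joins $B(v,m/5)$ to the boundary of $B(v,m/2)$.

In the first case of (I3), (I2) gives $\Phi(S)\ge c|S|^{9/10}$. Then (H) holds for every $q_0\in(p_c,1)$ by (I1). Thus Theorem 3(a) follows from Theorem 3(b), proved in Sections 3 and 4, and the polynomial growth case, proved in Section 5.

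We need cluster tails that are uniform in the parameter. The next lemma is a variant of a sprinkling argument in [Hu] and [DERST, Section 2].

**Lemma 4.** *Let $0<q_0<q_1<1$, and suppose that $\mathbb P_{q_0}(S\nleftrightarrow\infty)\le e^{-\varphi(S)}$ for all finite $S$, where $\varphi\ge0$. There is $c>0$ such that $|\partial S|\ge c\varphi(S)$ for all finite $S$, and*
$$\mathbb E_q\big[e^{c\varphi(C_v)};\ |C_v|<\infty\big]\le1\qquad\text{for all } v\in V,\ q\in[q_1,1].$$

*Proof.* We may assume $q<1$. Couple $\omega\subset\omega'$ with parameters $q_0$ and $q$. Let $\Psi(S)$ count the edges of $\partial S$ whose outer endpoint is joined to infinity by an $\omega$-path avoiding $S$. By Jensen's inequality,
$$e^{-\varphi(S)}\ge \mathbb P_{q_0}(S\nleftrightarrow\infty)=\mathbb E(1-q_0)^{\Psi(S)}\ge(1-q_0)^{\mathbb E\Psi(S)}.$$
Hence $|\partial S|\ge\mathbb E\Psi(S)\ge c'\varphi(S)$.

Delete the vertices of the infinite $\omega$-clusters. Let $K$ be the $\omega'$-cluster of $v$ in what remains, with $K=\varnothing$ if $v$ was deleted. For finite $S\ni v$, we have $K=S$ whenever the following hold: $\omega'\cap E(S)$ connects $S$, the edges counted by $\Psi(S)$ are $\omega$-closed, and the other edges of $\partial S$ are $\omega'$-closed. Therefore
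$$\mathbb P(K=S)\ge\mathbb P_q(C_v=S)\,\mathbb E\Big(\frac{1-q_0}{1-q}\Big)^{\Psi(S)}\ge\mathbb P_q(C_v=S)\Big(\frac{1-q_0}{1-q_1}\Big)^{c'\varphi(S)},$$
again by Jensen's inequality. Sum over $S$. ∎

## 3. Counting unions of large cells

In Sections 3 and 4 we assume (H). By Lemma 4 there is $c_1>0$ with
$$|\partial S|\ge c_1|S|^\alpha\quad\text{for all finite }S.\tag{1}$$

The next proof uses Karger's random contraction [Ka]. Counting cutsets by constructing a random one is the method of [EST]. Random contraction was combined with isoperimetry in the recent proof that isoperimetric dimension greater than one implies $p_c<1$; see [HST, Section 1.3] and the references there.

**Lemma 5.** *Let $s$ be large and put $h=s^{-\alpha}(\log s)^2$. Partition $V$ into connected, possibly infinite, cells with at least $s$ vertices each. Then for every $v$,*
$$\sum_{S}e^{-h|\partial S|}\le s^{-10},$$
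*where $S$ runs over the solid unions of cells that contain $v$.*

*Proof.* Start from the given partition $\mathcal P_0$. Given $\mathcal P_j$, let each part with fewer than $2^{j+1}s$ vertices choose one of its boundary edges, uniformly and independently. Merge along the chosen edges to obtain $\mathcal P_{j+1}$. By induction, all parts of $\mathcal P_j$ are connected and have at least $2^js$ vertices.

Suppose that the solid set $S$ is a union of at least two parts of $\mathcal P_j$. Then every finite part $P$ has a boundary edge outside $\partial S$. For $P\subset S$ this holds because $S$ is connected. Otherwise it holds because the components of $V\setminus S$ are infinite.

Put $b=|\partial P|$ and $k=|\partial P\cap\partial S|\le b-1$. By (1), $b\ge b_j:=c_1(2^js)^\alpha$. Concavity in $k\in[0,b-1]$ gives
$$\log\Big(1-\frac kb\Big)\ge-k\frac{\log b}{b-1}\ge-k\frac{\log b_j}{b_j-1}.$$
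The numbers $k$ sum to at most $2|\partial S|$. So with probability at least $\exp(-2|\partial S|\log b_j/(b_j-1))$, no edge of $\partial S$ is chosen in this round.

If this keeps happening, $S$ eventually becomes a single part. Thus $S$ is a part of some $\mathcal P_j$ with probability at least $e^{-h_0|\partial S|}$, where
$$h_0=2\sum_{j\ge0}\frac{\log b_j}{b_j-1}=O(s^{-\alpha}\log s)\le h/2.$$
The parts containing $v$ are nested, so at most one of each size appears. Hence $\sum_{|S|=m}e^{-h|\partial S|/2}\le1$ for each $m$. By (1), the full sum is at most $\sum_{m\ge s}e^{-c_1hm^\alpha/2}$, which is at most $s^{-10}$ for large $s$. ∎

## 4. Proof of Theorem 3(b)

### 4.1 Set-up

Fix $p_0\in(q_0,1]$, $x\in V$ and $y\in V\cup\{\infty\}$, and put $A=\{x,y\}\cap V$. Let $R$ be an integer, large in terms of $d,\alpha,c_0,q_0,p_0$ only. Set
$$n=R^2,\quad \varepsilon=R^{-3},\quad s=\lceil\exp(R^{4/3})\rceil,\quad h=s^{-\alpha}(\log s)^2,\quad \beta=2-2\alpha .$$
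Note that $\beta<\alpha$. We write $u\lesssim u'$ if $u\le R^{CR}u'$, where $C$ depends only on $d,\alpha,c_0,q_0,p_0$. These factors will be harmless because $R^{CR}=s^{o(1)}$.

Take $I=[p_0-\varepsilon/2,p_0+\varepsilon/2]$ if $p_0<1$, and $I=[1-\varepsilon,1]$ if $p_0=1$. Put $q=p_--\varepsilon$.

Let $(U_e)$ be independent variables taking the values $0,1,2,3$ with probabilities $q,\varepsilon,\varepsilon,1-p_+$. We omit the value $3$ if $p_+=1$, so every value has probability at least $\varepsilon$. Put
$$\omega_0=\{U=0\},\qquad\omega_-=\{U\le1\},\qquad\omega_+=\{U\le2\}.$$
Since $q\ge(q_0+p_0)/2$, Lemma 4 gives $c_2>0$, independent of $R$, with
$$\mathbb E_q\big[e^{c_2|C_v|^\alpha};\ |C_v|<\infty\big]\le1.\tag{2}$$

Until Section 4.8, **fix a solid set $\Lambda$ and set $U_e=0$ for $e\notin\bar E(\Lambda)$**. Every vertex outside $\Lambda$ then lies in an infinite $\omega_0$-cluster. All bounds will be uniform in $\Lambda,x,y$.

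In this section, "cluster" without qualification means $\omega_0$-cluster. A cluster, and each of its vertices, is called

- **tiny** if the cluster has fewer than $n$ vertices;
- **medium** if its size is in $[n,s)$;
- **big** if its size is at least $s$.

**Small** means tiny or medium.

### 4.2 Systems of cutsets

Fix an ordering of $V$. Let $\rho(v)$ be the distance from $v$ to the set of big vertices. The *parent* of a small vertex $v$ is its first neighbour $w$ with $\rho(w)=\rho(v)-1$. Following parents leads in $\rho(v)$ steps to a big vertex $\pi(v)$. For big $v$, put $\pi(v)=v$.

Let $F$ consist of the parent edges and the $\omega_0$-edges of big clusters. The components of $(V,F)$ are the **cells**. Each has at least $s$ vertices. A solid set $S$ is **admissible** if $\partial S\cap F=\varnothing$, that is, if it is a union of cells.

For a finite family $\mathcal S$ of solid sets, put
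$$\Gamma(\mathcal S)=\bigcup_{S\in\mathcal S}\partial S,\qquad W(\mathcal S)=\sum_{S\in\mathcal S}|\partial S|.$$
The *seeds* of $\mathcal S$ are the vertices of $A$ and the endpoints of the edges of $\Gamma(\mathcal S)$. Let $X(\mathcal S)$ be the smallest set that contains the seeds and contains all $\omega_+$-neighbours of each of its small vertices. It is finite, since small vertices lie in $\Lambda$.

Call $\mathcal S$ a **system** if its members are admissible and can be ordered $S_1,S_2,\dots$ so that each $S_i$ meets $X(\{S_1,\dots,S_{i-1}\})$. The empty family is a system. We often omit the argument $\mathcal S$.

**Lemma 6.** *In every configuration,*
$$\sum_{\mathcal S\text{ system}}\exp\big(-hW-s^{-10}|X|\big)\le1.$$

*Proof.* Put $u_S=e^{-h|\partial S|}$, and select each admissible set $S$ independently with probability $u_S/(1+u_S)$. For a system $\mathcal S$, consider the event that the selected sets meeting $X(\mathcal S)$ are exactly the members of $\mathcal S$. By Lemma 5, its probability is
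$$\prod_{S\in\mathcal S}u_S\prod_{S\text{ meets }X}(1+u_S)^{-1}\ge\exp\big(-hW-s^{-10}|X|\big).$$
If the events for $\mathcal S$ and $\mathcal S'$ both occur, induction along the ordering of $\mathcal S$ gives $\mathcal S\subset\mathcal S'$. By symmetry $\mathcal S=\mathcal S'$. So the events are disjoint. ∎

### 4.3 A system that determines the connection

The *label* of $v$ is the $\approx$-class of $\pi(v)$ in $\omega_-$. Labels are constant on cells. The *domain* $D(v)$ is the component of $v$ in the set of vertices with the same label as $v$.

Finite domains lie in $\Lambda$, and infinite domains carry the label of $\infty$. If $D$ is a finite domain, each edge of $\partial\hat D$ joins vertices with different labels. Hence $\hat D$ is admissible.

Start with $\mathcal S=\varnothing$. As long as some $v\in X(\mathcal S)$ has a finite domain whose hull is not in $\mathcal S$, add that hull. The process ends with a system $\mathcal S^*$. Write $X^*=X(\mathcal S^*)$ and $\Gamma^*=\Gamma(\mathcal S^*)$. An edge borders at most two domains, so
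$$W(\mathcal S^*)\le2|\Gamma^*|.\tag{3}$$

**Lemma 7.** *Let $\omega_-\subset\omega\subset\omega_+$ and $\omega'=\omega_-\cup(\omega\cap E(X^*))$. Then $x\approx y$ in $\omega$ if and only if $x\approx y$ in $\omega'$.*

*Proof.* We first show that if $v,w\in X^*$ are joined by a path in $G$ avoiding $\Gamma^*$, then they have the same label. This is clear if both domains are infinite or if they coincide.

Suppose instead that $D(v)$ is finite and $D(w)\ne D(v)$. The path cannot leave the hull of $D(v)$, so $D(w)$ lies in a finite component $K$ of $V\setminus D(v)$. Thus $D(w)$ is finite, and for the same reason $v$ lies in its hull. But $V\setminus K$ is an infinite connected set that contains $v$ and avoids $D(w)$. This is a contradiction.

Now take a self-avoiding $\omega$-path that starts in $A$ and either ends in $A$ or is infinite. Let $v,w$ be consecutive visits to $X^*$. If they are consecutive on the path, the edge $vw$ is in $\omega'$. Otherwise both have an $\omega_+$-neighbour outside $X^*$, so both are big. The segment between them avoids $\Gamma^*\subset E(X^*)$. So they have the same label, which means that $v\approx w$ in $\omega_-$.

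If the path is infinite, its last vertex $v$ in $X^*$ is big, and the rest of the path avoids $\Gamma^*$. Hence $D(v)$ is infinite and $v\approx\infty$ in $\omega_-$.

In all cases the two ends of the path are equivalent in $\omega'$. This proves one implication. The other follows from $\omega'\subset\omega$. ∎

Our task is now to bound an exponential moment of $|X^*|$.

### 4.4 Defects

A **defect** is a finite union $D$ of clusters of one of the following types.

- (a) $D$ is a single medium cluster.
- (b) $D$ is the union of the clusters meeting some ball $B(z,R)$, and all these clusters are tiny.
- (c) $D$ is a union of exactly $n$ tiny clusters, and $\omega_+\cap E(D)$ connects $D$.

Put $g(D)=c_2|D|^\alpha/2$ for type (a), and $g(D)=1$ otherwise. Whether $D$ is a defect, and the value of $g(D)$, depend only on $U$ restricted to $\bar E(D)$.

**Lemma 8.** *For every $v$,* $\ \mathbb E\sum_{\text{defects }D\ni v}e^{g(D)}\le s^{-10}$.

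*Proof.* Defects lie in $\Lambda$, so it suffices to prove the bound in infinite volume. We show that each type contributes $s^{-M_R}$ for some $M_R\to\infty$.

(a) By (2), the contribution is at most $\exp(-c_2R^{2\alpha}/2)$, and $2\alpha>4/3$.

(b) Applying (1) to balls gives $|B(z,R)|\ge cR^{1/(1-\alpha)}$. The centre $z$ is within distance $n+R$ of $v$, and $B(z,R)\nleftrightarrow\infty$ in $\omega_0$. By (H), the contribution is at most
$$e\,d^{\,n+R+1}\exp\big(-cR^{\alpha/(1-\alpha)}\big).$$
This suffices because $\alpha/(1-\alpha)>2$.

(c) Choose $n-1$ edges with values in $\{1,2\}$ that join the $n$ clusters into a tree, and change their values to $0$. Then $D$ becomes the cluster of $v$, and it has fewer than $n^2$ vertices. Given the new configuration, there are at most $\binom{dn^2}{n-1}$ possibilities for the set of changed edges. So the contribution is at most
$$e\binom{dn^2}{n-1}\Big(\frac{2\varepsilon}q\Big)^{n-1}\le e\,(C/R)^{R^2-1}.\qquad∎$$

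### 4.5 Planting defects

Let $\mathcal S$ be a system. Define
$$Y=\bigcup_{v\in X}B(v,\rho(v))\supset X.$$
From each $z\in Y$, explore the cluster of $z$ by breadth-first search, using the fixed ordering. Stop when the cluster is exhausted or $s$ vertices have been found. Let $Y^+$ be the set of all vertices found, and put $J=\bar E(Y^+)$.

Then $|J|\le ds|Y|$, and $Y^+$ contains the whole cluster of each small vertex of $Y$.

For a family $\mathcal D$ of defects, define its overlap
$$\operatorname{ov}(\mathcal D)=\sum_{D\in\mathcal D}|\bar E(D)|-\Big|\bigcup_{D\in\mathcal D}\bar E(D)\Big|.$$
Put $L=\log(1/\varepsilon)$ and
$$\Delta(\mathcal S)=\max_{\mathcal D}\Big(\sum_{D\in\mathcal D}g(D)-L\operatorname{ov}(\mathcal D)\Big)\ge0,$$
where $\mathcal D$ ranges over families of defects contained in $Y^+$.

**Lemma 9.** $\ \displaystyle \mathbb E\sum_{\mathcal S\text{ system}}\exp\big(\Delta-hW-s^{-8}|Y|\big)\le1.$

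*Proof.* **Step 1: the values on $J$ certify the system.** Suppose that $\mathcal S$ is a system in $U$, and that $U'$ agrees with $U$ on $J$.

The searches from the vertices of $Y$ run identically in $U$ and $U'$. So the same vertices of $Y$ are big. For $v\in X$, the value $\rho(v)$ and the parent of $v$ are determined by which vertices of $B(v,\rho(v))$ are big, so they are unchanged. Since $\Gamma\subset E(X)$, the members of $\mathcal S$ remain admissible.

For $\mathcal S'\subset\mathcal S$, the construction of $X(\mathcal S')$ uses only the edges at vertices of $X$ and whether those vertices are small. So these sets are unchanged too.

Thus $\mathcal S$ is a system in $U'$, with the same $X,Y,Y^+,J$ and $\Delta$. It follows that, for each fixed $\mathcal S$, the event that $\mathcal S$ is a system is a disjoint union of cylinders $\{U|_J=\tau\}$. All these quantities are constant on each cylinder.

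**Step 2: a modified configuration.** A *pattern* is a pair $\xi=(D,\sigma)$, where $D\subset\Lambda$ and $\sigma$ is an assignment of values on $\bar E(D)$ that makes $D$ a defect. Put
$$u_\xi=e^{g(D)}\,\mathbb P(U|_{\bar E(D)}=\sigma).$$
By Lemma 8, the patterns that involve a given edge have total weight at most $2s^{-10}$.

Select each pattern with probability $u_\xi/(1+u_\xi)$, independently of the other patterns and of $U$. Overwrite $U$ with the selected patterns, in a fixed order, and call the result $\tilde U$.

Fix a cylinder $(J,\tau)$ from Step 1 and a family $\mathcal D$ attaining $\Delta$ on it. Using $\tau$, regard $\mathcal D$ as a family of patterns. Put $J'=J\setminus\bigcup_{D\in\mathcal D}\bar E(D)$.

We have $\tilde U|_J=\tau$ if the selected patterns involving an edge of $J$ are exactly those of $\mathcal D$, and $U$ agrees with $\tau$ on $J'$. Hence
$$\mathbb P(\tilde U|_J=\tau)\ \ge\ e^{-2s^{-10}|J|}\prod_{\xi\in\mathcal D}u_\xi\cdot\mathbb P(U|_{J'}=\tau|_{J'})\ \ge\ e^{\Delta-2s^{-10}|J|}\,\mathbb P(U|_J=\tau).$$
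The last step holds because each repeated occurrence of an edge in the product contributes a factor of at least $\varepsilon$.

**Step 3.** Lemma 6 holds in every configuration, and in particular in $\tilde U$. Take expectations, decompose into the cylinders of Step 1, and apply Step 2. This gives
$$1\ge\mathbb E\sum_{\mathcal S\text{ system in }U}\exp\big(\Delta-hW-s^{-10}|X|-2s^{-10}|J|\big).$$
Finally, $|X|+2|J|\le(1+2ds)|Y|\le s^2|Y|$. ∎

### 4.6 The size of a system

**Lemma 10.** *Every system satisfies*
$$|\{v\in X:\rho(v)>R\}|\lesssim s^\beta\Delta\qquad\text{and}\qquad |Y|\lesssim1+W+s^\beta\Delta .$$

*Proof.* **Medium clusters.** Let $\mathcal M$ be the family of medium clusters meeting $Y$. These are defects contained in $Y^+$. Keep each $D\in\mathcal M$ independently with probability $t_D=\eta|D|^{\alpha-1}$, where $\eta=c_2/(2dL)\le1$.

The overlap of the kept family is the number of edges joining two distinct kept clusters. Since $t_Dt_{D'}\le(t_D^2+t_{D'}^2)/2$, its mean is at most $\frac d2\sum_D|D|t_D^2$. Therefore
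$$\Delta\ge\sum_{D\in\mathcal M}\Big(\frac{c_2}2|D|^\alpha t_D-\frac{Ld}2|D|t_D^2\Big)=\frac{c_2\eta}4\sum_{D\in\mathcal M}|D|^{2\alpha-1}\ge\frac{c_2\eta}4s^{-\beta}\sum_{D\in\mathcal M}|D|.$$

**Other defects.** Take a maximal family of defects of types (b) and (c) in $Y^+$ whose sets $\bar E(D)$ are pairwise disjoint. It has at most $\Delta$ members, each of size $\lesssim1$.

Let $Z_0$ be the union of these members, their neighbours, and the clusters in $\mathcal M$. Let $Z$ be $Z_0$ together with all tiny clusters that meet it. Then:

- $|Z|\lesssim s^\beta\Delta$;
- $Z$ contains every medium vertex of $Y$, and every tiny cluster that it meets;
- by maximality, $Z$ meets every defect of type (b) or (c) contained in $Y^+$.

**Deep vertices.** Call $z$ *deep* if $B(z,R)$ lies in $Y$ and contains no big vertex. Such a ball either contains a medium vertex or gives a defect of type (b) in $Y^+$. In both cases the ball meets $Z$. So there are $\lesssim s^\beta\Delta$ deep vertices.

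Every $v\in X$ with $\rho(v)>R$ is deep. This proves the first bound.

**The set $X$.** Consider the components of $\omega_+$ restricted to the small vertices of $X\setminus Z$. Each is a union of tiny clusters and contains no defect of type (c). So each has fewer than $n^2$ vertices.

Every small vertex of $X$ is joined to a seed by an $\omega_+$-path of small vertices of $X$. Hence each component contains a seed or is adjacent to $Z$. Every big vertex of $X$ is a seed or a neighbour of a small vertex of $X$. There are at most $2+2W$ seeds, so $|X|\lesssim1+W+|Z|$.

**The set $Y$.** Suppose that $v\in X$, $w\in B(v,\rho(v))$ and $\operatorname{dist}(v,w)>R+1$. Let $z$ be the vertex at distance $R+1$ from $w$ on a geodesic from $w$ to $v$. Then $B(z,R)\subset B(v,\rho(v)-1)$, so $z$ is deep.

Thus every vertex of $Y$ is within distance $R+1$ of $X$ or of a deep vertex. The second bound follows. ∎

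Since $\beta<1$, for large $R$ we obtain
$$|X|\le|Y|\le s(1+W+\Delta).\tag{4}$$
As $h\ge1/s$, this implies $s^{-8}|Y|\le1+hW+\Delta/2$. Lemma 9 now gives
$$\mathbb E\sum_{\mathcal S\text{ system}}e^{\Delta/2-2hW}\le e.\tag{5}$$

### 4.7 Sprinkling

Call an edge $vw$ *short* if $\rho(v),\rho(w)\le R$. Its *link* consists of $vw$ and the parent paths from $v$ to $\pi(v)$ and from $w$ to $\pi(w)$. A link has at most $2R+1$ edges.

For a finite family $\mathcal S$ of solid sets, let $k(\mathcal S)$ be the largest number of short edges of $\Gamma(\mathcal S)$ whose links are pairwise edge-disjoint. It depends only on $\mathcal S$ and $\omega_0$. Call $\mathcal S$ **blocked** if no short edge of $\Gamma(\mathcal S)$ has its link contained in $\omega_-$.

Fix $\mathcal S$ and condition on $\omega_0$. The remaining values $U_e$ are independent, and each equals $1$ with probability at least $\varepsilon$. So $\mathcal S$ is blocked with conditional probability at most $e^{-ak}$, where $a=\varepsilon^{2R+1}$.

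Given $\omega_0$, being blocked is an increasing event in $U$. Being a system is a decreasing event, since admissibility is fixed and the sets $X(\cdot)$ grow with $\omega_+$. By Harris's inequality,
$$\mathbb P(\mathcal S\text{ is a blocked system}\mid\omega_0)\le e^{-ak}\,\mathbb P(\mathcal S\text{ is a system}\mid\omega_0).$$
Together with (5) and $\Delta\ge0$, this yields
$$\mathbb E\sum_{\mathcal S\text{ blocked system}}e^{ak-2hW}\le e.\tag{6}$$

The system $\mathcal S^*$ is blocked, because each edge of $\Gamma^*$ joins vertices with different labels. From now on, evaluate all quantities at $\mathcal S^*$. By (5), (6) and the Cauchy–Schwarz inequality,
$$\mathbb E\exp\big(\Delta/4+ak/2-2hW\big)\le e.\tag{7}$$

Each link meets the links of $\lesssim1$ other edges, so $\Gamma^*$ has $\lesssim k$ short edges. By Lemma 10, it has $\lesssim s^\beta\Delta$ other edges. Using (3),
$$hW\lesssim s^{-\alpha}k+s^{\beta-\alpha}\Delta .$$
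Now $1/a\lesssim1$ and $\beta<\alpha$. So for large $R$ we have $3hW\le ak/2+\Delta/8$. The exponent in (7) is then at least $\Delta/8+hW$. By (4), this is at least $|X^*|/s^2-1$.

Fixing such an $R$, we conclude that, uniformly in $\Lambda,x,y$,
$$\mathbb E\,e^{|X^*|/s^2}\le e^2.\tag{8}$$

### 4.8 Infinite volume

Now sample $U$ on all of $E$, and let $\Lambda_m$ be the hull of $B(x,m)$. For $\omega_-\subset\omega\subset\omega_+$, let $f(\omega)$ be the indicator that $x\approx y$ in $\omega$. Let $f_m(\omega)$ be the same indicator after all edges outside $\bar E(\Lambda_m)$ have been opened. Then $f_m(\omega)\to f(\omega)$ for every such $\omega$.

By Lemma 7, $f_m$ depends only on the edges of $N_m=E(X^*)$, where $X^*$ is constructed with $\Lambda=\Lambda_m$. By (8) and Fatou's lemma, $K=\liminf|N_m|$ satisfies $\mathbb E\,e^{K/(ds^2)}\le e^2$.

Fix an outcome with $K<\infty$. Pass to a subsequence along which $|N_m|=K$ and $N_m$ converges pointwise to a set $N$. Passing to a further subsequence, we may assume that $N\subset N_m$ and that the sets $N_m\setminus N$ are pairwise disjoint.

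Suppose that $\omega$ and $\omega'$ lie between $\omega_-$ and $\omega_+$ and agree on $N$. There is $\omega''$ in the same range that agrees with $\omega$ on $N_m$ for the odd terms of the subsequence, and with $\omega'$ on $N_m$ for the even terms. Since $f_m(\omega'')$ converges, $f(\omega)=f(\omega')$.

Hence $N_I(x,y)\le|N|\le K$, and $p_0$ is stable. ∎

## 5. Graphs of polynomial growth

We complete the proof of Theorem 3(a) by a standard block argument, in the spirit of [Pe1, GP, MP]. Assume the second case of (I3). Fix $p_0\in(p_c,1]$ and a large $m\ge10\ell$, and let $A=\{x,y\}\cap V$.

Call $v$ *good* if the event in (I4) holds for $\omega_-$, and $\omega_-=\omega_+$ on $\bar E(B(v,m))$. Otherwise call $v$ *bad*. If $I$ is a small enough neighbourhood of $p_0$, each vertex is bad with probability at most $2e^{-\sqrt m}$.

Let $X$ be the union of the components $K$ of the bad set that satisfy $\operatorname{dist}(\hat K,A)\le m$. The next step shows in particular that all bad components are finite.

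**The size of $X$.** Take a maximal $m$-separated subset of $V$, called the net. Join net points at distance at most $3m$. For $t\ge1$, a ball of radius $tm$ contains at most $Ct^\nu$ net points, with $C$ independent of $m$.

Call a net point $z$ *spoiled* if $B(z,m)$ contains a bad vertex. This has probability $o(1)$ as $m\to\infty$, and depends only on edges in $B(z,3m)$. By passing to a well-separated subset, any $j$ given net points are all spoiled with probability at most $u^j$, where $u\to0$ as $m\to\infty$. So for large $m$, all spoiled components, and hence all bad components, are almost surely finite.

The net points within distance $m$ of a bad component $K$ lie in one spoiled component $K'$, and $\operatorname{diam}K\le3m|K'|$. Every vertex of $\hat K$ is within distance $\operatorname{diam}K$ of $K$, because a bi-infinite geodesic through it meets $K$ in both directions. Thus $K\subset X$ implies $\operatorname{dist}(K',A)\le5m|K'|$.

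At most $C^j$ connected sets of $j$ net points satisfy this last inequality, with $C$ independent of $m$. So the total size $\Sigma$ of the spoiled components that satisfy it obeys
$$\mathbb E\,e^{\Sigma}\le\prod_{j\ge1}\big(1+(eu)^j\big)^{C^j}<\infty$$
for large $m$. Since $|X|\le|B(o,m)|\,\Sigma$, the size of $X$ has an exponential moment, uniformly in $x,y$.

**The edges of $X$ determine the connection.** For good $v$, let $Q(v)$ be the $\omega_-$-cluster that contains the unique crossing in (I4). The definition of goodness gives two facts.

1. If $v,w$ are good and within distance $\ell$, then $Q(v)=Q(w)$.
2. If a good vertex $v$ lies on an $\omega_+$-path that reaches distance $m$ from $v$, then $v\in Q(v)$.

The hulls of two distinct bad components are either at distance at least $2$, or one contains the other together with its neighbours. An infinite increasing chain of hulls would therefore exhaust $V$. So each bad component outside $X$ lies in a maximal hull of such a component.

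Call these maximal hulls *remote*. They are pairwise nonadjacent and at distance more than $m$ from $A$. Both endpoints of an edge of $\omega_+\setminus\omega_-$ are bad, so the edge lies in $E(X)$ or inside a remote hull.

Let $\omega_-\subset\omega\subset\omega_+$. Take a self-avoiding $\omega$-path from $A$ that ends in $A$ or is infinite. Suppose it enters a remote hull from a vertex $v$ and next leaves it to a vertex $w$.

The outer boundary vertices of that hull are good, and they are $\ell$-connected by (I3). Facts 1 and 2 give $v\in Q(v)=Q(w)\ni w$. So each passage through a remote hull can be replaced by an $\omega_-$-path. Also, an infinite path has infinitely many vertices outside the remote hulls.

It follows that whether $x\approx y$ depends only on $\omega\cap E(X)$. Hence $N_I(x,y)\le d|X|$, and Theorem 3(a) is proved. ∎

## 6. Proofs of Theorems 1 and 2

Let $G$ be transitive and $p_0\in(p_c,1]$. Take $I=[p_-,p_+]$ and $c$ from Theorem 3, and let $M=\sup_{x,y}\mathbb E\,e^{cN_I(x,y)}$. Sections 6.1 and 6.2 use only stability, so they also apply to every bounded-degree graph satisfying (H), for $p_0>q_0$.

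### 6.1 Cluster repulsion

Let $p_0<1$, and let $\omega$ be the configuration with parameter $p_0$ in the standard coupling. Suppose that $C_o$ is finite in $\omega$. Each of the $T_o$ edges joining $C_o$ to an infinite cluster is closed and pivotal for $o\approx\infty$.

Given $\omega$, these edges belong to $\omega_+$ independently with probability $b=(p_+-p_0)/(1-p_0)>0$. Each one that does is counted by $N_I(o,\infty)$. Therefore
$$\mathbb E_{p_0}\big[(1+b(e^c-1))^{T_o};\ |C_o|<\infty\big]\le M.$$
Markov's inequality gives the bound $Me^{-c't}$. The probability in Theorem 2 is also at most $1-\theta(p_0)<1$, so the prefactor can be removed by decreasing $c'$. This proves Theorem 2. ∎

### 6.2 The percolation probability

Let $f$ be the indicator of an event determined by $j$ relations $x_i\approx y_i$. Between $\omega_-$ and $\omega_+$, it depends only on a set $N\subset\omega_+\setminus\omega_-$ with $\mathbb E\,e^{c|N|/j}\le M$, by Hölder's inequality.

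For $t\in[0,1]$, add each edge of $\omega_+\setminus\omega_-$ to $\omega_-$ independently with probability $t$. The result is percolation with parameter $p=p_-+t(p_+-p_-)$. Hence
$$\mathbb E_p f=\mathbb E\sum_{N'\subset N}t^{|N'|}(1-t)^{|N\setminus N'|}f(\omega_-\cup N').\tag{9}$$
For complex $t$, the sum is a polynomial of modulus at most $(|t|+|1-t|)^{|N|}$. So the right side of (9) is holomorphic, and bounded by $M$, on the open ellipse
$$\{t\in\mathbb C:\ |t|+|1-t|<e^{c/j}\}\supset[0,1].$$
Taking $f=\mathbf 1\{o\approx\infty\}$ shows that $\theta$ is analytic at $p_0$.

### 6.3 The free energy

For nonamenable $G$, analyticity of $\kappa$ on $(p_c,1)$ is proved in [HH]. Let $G$ be amenable, with Følner sets $\Lambda_i$. Let $K_i$ be the number of clusters contained in $\Lambda_i$. Then $\mathbb E_pK_i/|\Lambda_i|\to\kappa(p)$. By Russo's formula,
$$\frac{d}{dp}\mathbb E_pK_i=-\frac1{1-p}\sum_{vw\in\bar E(\Lambda_i)}\mathbb P_p\big(C_v\ne C_w,\text{ and }C_v\text{ or }C_w\text{ lies in }\Lambda_i\big).$$
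Each probability is at most $1-p$. Divide by $|\Lambda_i|$, integrate, and use bounded convergence to get
$$\kappa(p)=\frac12\sum_{w:\,ow\in E}\int_p^1\frac{\mathbb P_u(o\not\approx w)}{1-u}\,du.$$
The integrand is analytic on $(p_c,1)$ by Section 6.2, so $\kappa$ is too.

### 6.4 Moments of the finite cluster

We need the following bounds for finite connected $S$:
$$\Phi(S)\ge c|S|^{1/2},\qquad\Phi(S)\ge c\operatorname{diam}S.\tag{10}$$
The first follows from (I2) and (I3). For the second, by passing to a component and its hull, it suffices to show that $|\partial S|\ge c\operatorname{diam}S$ for solid $S$.

*Polynomial growth.* By (I3), the outer endpoints of $\partial S$ form a set of diameter at most $\ell|\partial S|$. A bi-infinite geodesic through any $v\in S$ meets this set in both directions. So $v$ is within distance $\ell|\partial S|$ of the set, and the bound follows.

*Superpolynomial growth.* Let $r_0$ be a large constant. We claim that each $v\in S$ satisfies
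$$\sum_{e\in\partial S}(1+\operatorname{dist}(v,e))^{-2}\ge(1+r_0)^{-2}.\tag{11}$$
If not, then $B(v,r_0)\subset S$, and for every $r$ at most $(r+1)^2$ edges of $\partial S$ are within distance $r$ of $v$. Put $a_r=|S\cap B(v,r)|$. Isoperimetry gives
$$c\,a_r^{9/10}\le(r+1)^2+d(a_{r+1}-a_r).$$
Since $a_{r_0}\ge r_0^3$, induction gives $a_r\ge r^3$ for all $r\ge r_0$. This contradicts the finiteness of $S$.

Now sum (11) over vertices $v_i\in S$ with $\operatorname{dist}(v_0,v_i)=i$, for $0\le i\le\operatorname{diam}S$. Each edge contributes at most $3$. This proves (10).

Write $\chi_j=\sum_{r\ge0}H_r$, where $H_r(p)$ is the sum of
$$\mathbb P_p(o\approx x_1,\dots,o\approx x_j,\ o\not\approx\infty)$$
over all $(x_1,\dots,x_j)$ with $\max_i\operatorname{dist}(o,x_i)=r$.

By Section 6.2, all the $H_r$ extend holomorphically to a neighbourhood of one closed ellipse $\mathcal E$ with foci $p_\pm$. On $\mathcal E$ they satisfy $|H_r|\le Md^{j(r+1)}$. We may assume $p_->p_c$. Then (I1), Lemma 4 and (10) give, uniformly in $p\in I$,
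$$0\le H_r(p)\le\mathbb E_p\big[|C_o|^j;\ r\le\operatorname{diam}C_o<\infty\big]\le Ce^{-c'r}.$$

Let $\psi$ be continuous on $\mathcal E$, equal to $1$ on $I$ and to $0$ on $\partial\mathcal E$, and harmonic in between. The maximum principle for the subharmonic function $\log|H_r|$ gives
$$\log|H_r|\le C'-c'r\psi+C'r(1-\psi)\quad\text{on }\mathcal E.$$
Hence $\sum_rH_r$ converges uniformly on a complex neighbourhood of $I$ where $\psi$ is close enough to $1$. So $\chi_j$ is analytic at $p_0$. This completes the proof of Theorem 1. ∎
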